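\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}


\begin{document}
\title{Arithmetic monodromy of sparse hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a finite set that spans $\Z^n$ affinely, $n\geqslant 2$. The nondegenerate Laurent polynomials with support $A$ define a family of hypersurfaces in $(\C^\star)^n$, whose monodromy group acts on the pure part of the middle homology. For $\#A=n+2$, one obtains the integral hypergeometric groups. It is not known in general which of these groups are arithmetic and which are thin.

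We prove that the monodromy is arithmetic whenever the interior of the Newton polytope contains seven collinear lattice points. Hence, in each dimension, only finitely many families of positive geometric genus have thin monodromy. In particular, only finitely many hypergeometric groups with at most five gamma factors are thin. The proof rests on a Zariski theorem: adding monomials within the Newton polytope induces a surjection on the fundamental groups of the discriminant complements if and only if it changes none of the face lattices. This answers a question of Forsg\aa rd and Matusevich.
\end{abstract}

\footnote{{\bf MSC-2020 Classification:} 14D05, 14M25, 22E40, 33C80}

\section{Introduction}

\subsection{Thin and arithmetic monodromy}
Let $A\subset\Z^n$ be a finite set with convex hull $P$, and let $\C^A$ be the space of Laurent polynomials $f=\sum_{a\in A}c_ax^a$. We call $f$ \emph{nondegenerate} if, for every face $F$ of $P$ including $P$ itself, the truncation $f_F=\sum_{a\in A\cap F}c_ax^a$ has no singular zero in $(\C^\star)^n$. Such polynomials form a Zariski open set $\cU_A$, over which the hypersurfaces $Z_f=\{f=0\}\subset(\C^\star)^n$ form a fibre bundle. Let $V_\Z$ be the quotient of $H_{n-1}(Z_f,\Z)$ by the radical of the intersection form, and put $V=V_\Z\otimes\Q$. The \emph{monodromy group} $\Gamma_A$ is the image of $\pi_1(\cU_A)$ in the group $\Aut(V_\Z)$ of isometries, which is orthogonal for odd $n$ and symplectic for even $n$.

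An integral linear group is \emph{arithmetic} if it has finite index in the integer points of its Zariski closure, and \emph{thin} otherwise. The question whether monodromy groups are arithmetic goes back to \cite{GS}. For all hypersurfaces of a given degree in projective space, A.~Beauville \cite{Be} answered it positively, using \cite{Eb,Ja}. His method needs enough monomials to produce prescribed singularities.

At the other extreme are the supports with $n+2$ elements, which give one-parameter families. A \emph{gamma vector} of \emph{length} $l$ is a list $\gamma=(\gamma_1,\dots,\gamma_l)$ of nonzero integers with sum $0$ and greatest common divisor $1$, no two of which are opposite. Write
\[
\frac{\prod_{\gamma_i<0}(x^{-\gamma_i}-1)}{\prod_{\gamma_i>0}(x^{\gamma_i}-1)}=\frac{q_\infty(x)}{q_0(x)}
\]
in lowest terms. The \emph{hypergeometric group} $\Gamma(\gamma)$ is generated by the companion matrices of $q_0$ and $q_\infty$, see \cite{BH}. It corresponds to $l$ points of $\Z^{l-2}$ with the affine relation $\gamma$.

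P.~Sarnak \cite{Sa} asked which hypergeometric groups are thin. The group of the mirror quintic is thin \cite{BT}, and so are infinitely many groups of hyperbolic signature \cite{FMS}. A symplectic group is arithmetic if the leading coefficient of $q_\infty-q_0$ is at most $2$ in absolute value \cite{SV}. Further infinite arithmetic families are obtained from particular pairs of low degree by multiplying them with polynomials in a power of $x$, see \cite{Ve17} for the orthogonal case and \cite{Sah} for the symplectic one.

\subsection{Main results}
The support $A$ is \emph{reduced} if it spans $\Z^n$ as an affine lattice.

\begin{Theorem}\label{thm:arithmetic}
Let $A\subset\Z^n$ be reduced, $n\geqslant2$. If the interior of $P$ contains seven collinear points of $\Z^n$, then $\Gamma_A$ has finite index in $\Aut(V_\Z)$.
\end{Theorem}

The seven points need not belong to $A$. Recall that the number of interior lattice points of $P$ is the geometric genus of $Z_f$.

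\begin{Corollary}\label{cor:finite}
Fix $n\geqslant2$. Up to affine automorphisms of $\Z^n$, there are only finitely many reduced supports $A\subset\Z^n$ such that $P$ has an interior lattice point and $\Gamma_A$ is thin.
\end{Corollary}

\begin{proof}
If $P$ has more than $6^n$ interior lattice points, two of them are congruent modulo $6$. The segment joining them contains seven lattice points, so Theorem \ref{thm:arithmetic} applies. By \cite{LZ}, only finitely many lattice polytopes have between $1$ and $6^n$ interior lattice points, up to equivalence. Each of them contains finitely many supports.
\end{proof}

For a gamma vector, the existence of an interior lattice point reads as follows, where braces denote fractional parts:
\begin{equation}\label{eq:level}
\{\gamma_1\tau\}+\dots+\{\gamma_l\tau\}=1\ \text{ for some $\tau\in\R$ with all $\gamma_i\tau\notin\Z$.}
\end{equation}

\begin{Corollary}\label{cor:hyp}
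Fix $l\geqslant4$. The group $\Gamma(\gamma)$ is arithmetic for all but finitely many gamma vectors of length $l$ that satisfy \eqref{eq:level}. In particular:

-- among the gamma vectors of length $l$ with a single negative entry, only finitely many give thin groups;

-- among all gamma vectors of length at most $5$, only finitely many give thin groups.
\end{Corollary}

\begin{Remark}
$\mathbf{1.}$ The vectors with one negative entry are those of the mirrors of weighted projective spaces. The quintic $(-5,1,1,1,1,1)$ shows that exceptions do occur. We do not determine them.

$\mathbf{2.}$ Condition \eqref{eq:level} cannot be dropped for $l=7$. Indeed, the groups attached to $(2,2,k,-1,-1,-1,-k-1)$ are thin for all odd $k\geqslant5$, by \cite[Theorem 1]{FMS}. We do not settle the case $l=6$ without \eqref{eq:level}, and the complete classification asked for in \cite{Sa} remains open.
\end{Remark}

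To prove Theorem \ref{thm:arithmetic}, we show that the missing monomials can be added without changing the monodromy. This holds already for fundamental groups. If $A\subset B$ have the same convex hull, then $\cU_A=\cU_B\cap\C^A$.

\begin{Theorem}\label{thm:zariski}
Let $A\subset B\subset\Z^n$ be finite sets with the same convex hull $P$. The map $\pi_1(\cU_A)\to\pi_1(\cU_B)$ is surjective if and only if $A\cap F$ and $B\cap F$ span the same affine lattice for every face $F$ of $P$.
\end{Theorem}

In one variable, the surjectivity is due to A.~Esterov and L.~Lang \cite{EL}. J.~Forsg\aa rd and L.~F.~Matusevich \cite{FM} proved it, for the largest admissible $B$, when $n\leqslant2$ or when $A$ itself has a point in the interior of $P$. In \cite[Section 4]{FM}, they raise the question whether it holds in general, and give a support in $\Z^3$ to which their method does not apply. Theorem \ref{thm:zariski} answers this question. The general case is the one we need, since a support with $n+2$ elements has no interior point when $\gamma$ has at least two entries of each sign.

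\subsection{Techniques and perspectives}
A coordinate hyperplane is far from transverse to the discriminant, so the usual Zariski theorems do not give Theorem \ref{thm:zariski}. We add one monomial $vx^m$ and consider the radius of the largest disc in the $v$-plane whose loops all come from $\cU_A$. As in Hartogs' classical theorem, the logarithm of this radius is plurisuperharmonic. If the radius is finite, we compute its order in a toric degeneration in two ways, and find that the results contradict the integrality of $m$. For related uses of coverings in Lefschetz theorems, see \cite{No}.

Once the seven monomials are present, the family contains the vanishing cycles of a sum $W(y)-w^6$, where $W$ is a Laurent polynomial in $n-1$ variables. In the orthogonal case, their reflections yield the Burau representation evaluated at the monodromy of $W$ at infinity. This monodromy has a large Jordan block, and we use it to build a unipotent element by iterated commutators. Proving arithmeticity through unipotent elements, including in the Burau representation, follows T.~N.~Venkataramana \cite{Ve14,Ve17}.

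Theorem \ref{thm:zariski} applies to any local system on $\cU_B$. For instance, it removes the interior point hypothesis from the invariance of nonresonant $A$-hypergeometric monodromy proved in \cite{FM}.

\subsection{Organisation of the paper}
Section \ref{sec:settings} collects what we need on discriminants and thimbles, together with a criterion for arithmeticity. Theorem \ref{thm:zariski} is proved in Section \ref{sec:adding}. Theorem \ref{thm:arithmetic} and Corollary \ref{cor:hyp} are proved in Section \ref{sec:proofs}.

\section{Settings}\label{sec:settings}

\subsection{Discriminants}\label{sec:discr}
Here and in Section \ref{sec:adding}, we place $\Z^n$ at height one in $\Z^{n+1}$ and let $x$ range over $(\C^\star)^{n+1}$. We write $\Z A$ and $\N A$ for the group and the semigroup generated by $A$, and $A_F$ for $A\cap F$.

The points $(x^a)_{a\in A}$ form a smooth cone $X_A$ in the dual space of $\C^A$. Let $\nabla_A\subset\C^A$ be the closure of the set of polynomials with a singular zero in the torus. It is an irreducible cone. If it is a hypersurface, we call $A$ \emph{non-defective} and denote its equation by $\Delta_A$. Otherwise we put $\Delta_A=1$. We use the following facts from \cite[Chapters 1, 8 and 10]{GKZ}.

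\smallskip
(D1) Let $A$ be non-defective and $p\in\nabla_A$ general. The conormal line of $\nabla_A$ at $p$ is spanned by a point $\xi\in X_A$, and the linear function $p$ vanishes on the tangent space of $X_A$ at $\xi$. In particular, $\Delta_A$ involves all the variables $c_a$.

(D2) A full-dimensional support is non-defective if and only if some $f\in\C^A$ has a singular zero with nondegenerate Hessian in $(\C^\star)^n$.

(D3) The complement of $\cU_A$ is defined by the principal determinant
\[E_A=\prod_F\Delta_{A_F}^{\mult(A,F)}.\]
The exponent $\mult(A,F)\geqslant1$ depends only on the semigroup $\N A+\Z A_F$, and $\mult(A,P)=1$.

(D4) If $A\subset B$ have the same convex hull, the restriction of $E_B$ to $\C^A$ is $E_A^{[\Z B:\Z A]}$, up to a constant. Indeed, $E_A$ is the $A$-resultant of the logarithmic derivatives of $f$. The $B$-resultant restricts to a power of the irreducible $A$-resultant, and the degrees give the exponent.

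\smallskip
By (D2), non-defectivity passes from $A_F$ to $B_F$. Also, a support with a point $m$ in the relative interior of its convex hull is non-defective. To see this, take $f$ with positive coefficients and subtract from $x^{-m}f$ its minimum on the positive orthant.

We will also use Puiseux expansions with parameters. Let $Y$ be an irreducible variety and $v$ a nonzero algebraic function on $Y\times\C$. Near a general point of $Y\times\{0\}$, each branch of $v$ has the form $s^\nu C(u,s^{1/k})$, where $(u,s)\in Y\times\C$, $\nu\in\Q$, and $C$ is holomorphic and nowhere zero.

\subsection{Thimbles}\label{sec:thimbles}
Consider a reduced support in $\Z^d$ that contains $0$ as an interior point, and a general polynomial $W$ with this support. The function $W$ on $T=(\C^\star)^d$ is Morse, has distinct critical values, and is a locally trivial fibration away from them. For large $\tau$, the space $H=H_d(T,W^{-1}(\tau);\Q)$ has a distinguished basis of thimbles $\delta_1,\dots,\delta_N$, see \cite{DS}.

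We normalise the Seifert form $S$ on $H$ so that its matrix is upper triangular with $1$ on the diagonal. The entries above the diagonal are, up to sign, the intersection numbers of the vanishing cycles $\partial\delta_\alpha$. The nonzero ones are the edges of the \emph{Dynkin graph}. The monodromy $\mu$ along a large circle is the product of the Picard--Lefschetz transformations of the $\delta_\alpha$. For even $d$, the operator $t$ defined by
\begin{equation}\label{eq:t}
S(h',h)=S(h,th')
\end{equation}
is equal to $\mu^{\pm1}$, see \cite[Chapter 2]{AGV}.

\begin{Lemma}\label{lem:jordan}
Let $d\geqslant2$. The operator $\mu$ is quasi-unipotent. It has one Jordan block of size $d+1$, with eigenvalue $1$, and all its other blocks have size at most $d$. The Dynkin graph is connected.
\end{Lemma}

\begin{proof}
Consider the exact sequence $0\to H_d(T)\to H\to H_{d-1}(W^{-1}(\tau))$. By the monodromy theorem \cite{Ka}, there is $k\geqslant1$ such that $(\mu^k-1)^d$ vanishes on the last term. The image of $(\mu^k-1)^d$ on $H$ thus lies in the line $H_d(T)$, which is fixed by $\mu$. So there is at most one block of size greater than $d$, and it has size $d+1$ and eigenvalue $1$.

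To see that this block exists, take $W$ with positive coefficients. Integrate $\frac{dy_1}{y_1}\cdots\frac{dy_d}{y_d}$ over the compact relative cycle $\{y\in\R_{>0}^d\mid W(y)\leqslant\tau\}$. The result is asymptotic to $c(\log\tau)^d$ with $c>0$. By regularity \cite{Ka}, it is a finite sum of terms $\tau^\beta(\log\tau)^j\phi(1/\tau)$, with $\phi$ holomorphic and $j$ smaller than the size of some block of $\mu$. Hence some block has size greater than $d$.

The components of the Dynkin graph give a $\mu$-invariant decomposition of $H$ and a partition of the critical values. Elementary changes of distinguished basis preserve both. Exactly one summand contains a block of size $d+1$. Loops in the space of general $W$ commute with $\mu$, so they preserve this summand. They also permute the critical values transitively, because the discriminant is irreducible. Hence there is only one summand.
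\end{proof}

\begin{Lemma}\label{lem:span}
Let $B\subset\Z^n$, $n\geqslant2$, be reduced and contain $0$ as an interior point. For general $f\in\C^B$, the space $V$ is spanned by the vanishing cycles of a distinguished basis of $f$.
\end{Lemma}

\begin{proof}
These cycles span the kernel of $H_{n-1}(Z_f)\to H_{n-1}((\C^\star)^n)$, and the target is pure of weight $-2(n-1)$. The space $V$ is the image of homology in Borel--Moore homology, so it is pure of weight $-(n-1)$. The weights differ, so the kernel maps onto $V$.
\end{proof}

\subsection{A criterion for arithmeticity}\label{sec:criterion}
In this subsection, $V_\Z$ is any lattice with a nondegenerate form such that $\langle x,y\rangle=\varepsilon\langle y,x\rangle$, $\varepsilon=\pm1$, and $\Gamma$ is a subgroup of $\Aut(V_\Z)$. A \emph{root} is a nonzero $\rho\in V_\Z$ such that the map $s_\rho:y\mapsto y-\langle y,\rho\rangle\rho$ belongs to $\Gamma$. For $\varepsilon=1$, this forces $\langle\rho,\rho\rangle=2$. A set of roots is \emph{connected} if it does not split into two nonempty orthogonal parts.

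For $v,x\in V$, define the endomorphism
\[v*x:\ y\longmapsto\langle y,v\rangle x-\varepsilon\langle y,x\rangle v.\]
If $v\neq0$ is isotropic, then $v*v^\perp$ is the Lie algebra of the unipotent radical of the stabiliser of the line $\Q v$.

\begin{Definition}
A nilpotent endomorphism $\nu$ is \emph{visible} if $\exp(k\nu)\in\Gamma$ for some integer $k\geqslant1$. For isotropic $v\neq0$, we set $L(v)=\{x\in v^\perp\mid v*x\text{ is visible}\}$.
\end{Definition}

We use three facts.

\smallskip
(U1) In a rational Lie algebra of nilpotent endomorphisms, the visible elements form a subspace, by the Malcev correspondence. So $L(v)$ is a subspace. Clearly $gL(v)=L(gv)$ for $g\in\Gamma$.

(U2) If a root $\rho$ is orthogonal to $v$ but not to $L(v)$, then $\rho\in L(v)$. Indeed, $s_\rho$ preserves $L(v)$.

(U3) Let $V_0\subset V$ be nondegenerate. Assume that it is symplectic of dimension at least $4$, or orthogonal of dimension at least $5$ and Witt index at least $2$. Let $v,\tilde v\in V_0$ be isotropic, with $\langle v,\tilde v\rangle\neq0$, $L(v)\supset v^\perp\cap V_0$ and $L(\tilde v)\supset\tilde v^\perp\cap V_0$. Then $\Gamma$ contains a finite index subgroup of $\Aut(V_0\cap V_\Z)$, acting trivially on $V_0^\perp$.

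\smallskip
The last fact is a case of a theorem of Tits, Vaserstein, Raghunathan and Venkataramana, see \cite{Ve14} and \cite[Theorem 1]{Ve22}. In an absolutely almost simple $\Q$-group of real rank at least two, arithmetic subgroups of the unipotent radicals of two opposite proper parabolic $\Q$-subgroups generate an arithmetic group.

The next statement is a variant of results in \cite{Ja} and \cite{Ve17}.

\begin{Proposition}\label{prop:criterion}
Assume that $V$ is spanned by a connected set of roots and that one of the following holds:

(a) $\varepsilon=-1$ and there are two roots with product $1$;

(b) $\varepsilon=1$ and there is a nondegenerate subspace $V_0$, of dimension at least $5$ and Witt index at least $2$, such that $L(v)\supset v^\perp\cap V_0$ for all nonzero isotropic $v\in V_0$.

\noindent Then $\Gamma$ has finite index in $\Aut(V_\Z)$.
\end{Proposition}

\begin{proof}
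In case (a), let $V_0$ be the plane spanned by the two roots. Their transvections generate $\SL_2(\Z)$, acting trivially on $V_0^\perp$. So the inclusion $L(v)\supset v^\perp\cap V_0$ holds in this case too.

We first show that $V_1:=L(v)\cap V_0^\perp$ does not depend on the nonzero isotropic vector $v\in V_0$. Let $w\in L(v)\cap V_0^\perp$ be nonzero. In case (a), the visible elements of $V_0*w\subset w*w^\perp$ form a nonzero $\SL_2(\Z)$-invariant subspace, so they are all of $V_0*w$. In case (b), let $v$ and $v'$ span an isotropic plane in $V_0$. Choose $x\in V_0$ orthogonal to $v'$ but not to $v$. Some element $\exp(k\,v'*x)\in\Gamma$ fixes $w$ and sends $v$ to $v+cv'$ with $c\neq0$. Thus $(v+cv')*w$ is visible. Since $v*w$, $v'*w$ and $v*v'$ span a Lie algebra of nilpotent endomorphisms, $w\in L(v')$ by (U1). Any two isotropic lines of $V_0$ are orthogonal to a common isotropic line, and the claim follows.

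Next, let $\rho$ be a root that is not orthogonal to $V_0\oplus V_1$. Write $\rho=\rho_0+\rho_1$ with $\rho_0\in V_0$ and $\rho_1\in V_0^\perp$. We show that $\rho_1\in V_1$. If $\rho_0=0$, this is (U2). Let $\rho_0\neq0$. In case (b), choose an isotropic $v\in V_0$ that is orthogonal but not proportional to $\rho_0$. Then $\rho$ is not orthogonal to $v^\perp\cap V_0$. So $L(v)$ contains $\rho$ by (U2), and hence $\rho_1$. In case (a), the vector $\rho'=-\rho_0+\rho_1$ is also a root. The visible elements $\rho*\rho$ and $\rho'*\rho'$ commute, and their difference is $4\rho_0*\rho_1$. So $\rho_1\in L(\rho_0)$.

Thus every root lies in $V_0\oplus V_1$ or is orthogonal to it. By connectedness, $V=V_0\oplus V_1$. Hence $L(v)=v^\perp$ for all nonzero isotropic $v\in V_0$. If $\dim V=2$ we are done, and otherwise we apply (U3) to $V$.
\end{proof}

\section{Adding a monomial}\label{sec:adding}

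The main step towards Theorem \ref{thm:zariski} is the following.

\begin{Proposition}\label{prop:add}
Let $m\in P\setminus A$, let $F$ be the smallest face of $P$ containing $m$, and put $B=A\cup\{m\}$. If $m\in\Z A_F$, then $\pi_1(\cU_A)\to\pi_1(\cU_B)$ is surjective.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:zariski}]
If the face lattices agree, add the points of $B\setminus A$ one at a time and apply Proposition \ref{prop:add}.

Otherwise, take a minimal face $F$ with $k=[\Z B_F:\Z A_F]>1$. By minimality, $B$ has a point in the relative interior of $F$, so $B_F$ is non-defective. By (D3), $\Delta_{B_F}$ is a simple factor of $E_{B_F}$. Hence the winding number of $E_{B_F}(f_F)$ maps $\pi_1(\cU_B)$ onto $\Z$. By (D4), it maps $\pi_1(\cU_A)$ into $k\Z$.
\end{proof}

For the rest of this section, we keep the notation and the hypothesis of Proposition \ref{prop:add}.

\subsection{Critical values}
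For $f\in\cU_A$, a \emph{critical value} is a number $v$ such that $f+vx^m\notin\cU_B$. Critical values are nonzero, and they are homogeneous of degree one in $f$. They form a finite unramified covering of the complement $\Omega\subset\cU_A$ of some hypersurface in $\C^A$. We write $\partial_a$ for $\partial/\partial c_a$.

Consider the polytope
\[\Sigma=\Big\{\lambda\in\R_{\geqslant0}^A\ \Big|\ \sum_a\lambda_aa=m\Big\}.\]
Its elements are supported on $A_F$ and satisfy $\sum\lambda_a=1$. One of them is positive on all of $A_F$. For a face $G$, put $\lambda(G)=\sum_{a\in A_G}\lambda_a$. Let $\theta^-(G)$ and $\theta^+(G)$ be the minimum and the maximum of $\lambda(G)$ on $\Sigma$.

\begin{Lemma}\label{lem:integrality}
If $G$ meets $F$ and does not contain $m$, then $\theta^-(G)<\theta^+(G)$.
\end{Lemma}

\begin{proof}
Take $\lambda\in\Sigma$ positive on $A_F$. Then $0<\lambda(G)<1$. The existence of such a $\lambda$ also shows that the affine span of $\Sigma$ consists of all real solutions of $\sum\lambda_aa=m$ supported on $A_F$. One of these is integral, since $m\in\Z A_F$. So $\lambda(G)$ is not constant on $\Sigma$.
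\end{proof}

The graph of a local branch $v$ lies in $\{\Delta_{B_{F'}}=0\}$ for some face $F'\ni m$. By (D1), after shrinking $\Omega$, there is at each point an $x$ such that
\begin{equation}\label{eq:gradient}
\partial_av=-x^{a-m}\ \text{ for }a\in A_{F'},\qquad\partial_av=0\ \text{ for }a\notin A_{F'}.
\end{equation}
As $F\subset F'$, it follows that
\begin{equation}\label{eq:HJ}
\prod_{a\in A_F}|\partial_av|^{\lambda_a}=1\quad\text{for all }\lambda\in\Sigma.
\end{equation}

\begin{Lemma}\label{lem:growth}
For a face $G$, put $f^\epsilon=f_G+\epsilon(f-f_G)$. There is a dense Zariski open set $\Omega_G\subset\C^A$ with the following property. For $f$ in a compact subset of $\Omega_G$ and all small $\epsilon\neq0$, we have $f^\epsilon\in\Omega$, and all critical values of $f^\epsilon$ satisfy $|v|\geqslant c|\epsilon|^{1-\theta^+(G)}$ with a uniform $c>0$.
\end{Lemma}

\begin{proof}
Near a general $f$, we have $f^\epsilon\in\Omega$ for small $\epsilon\neq0$, and we can write $v(f^\epsilon)=\epsilon^\kappa C(f,\epsilon^{1/k})$ with $C$ nowhere zero. Differentiating in $c_a$, we find that $(\partial_av)(f^\epsilon)$ is $O(\epsilon^\kappa)$ for $a\in G$ and $O(\epsilon^{\kappa-1})$ for $a\notin G$. Then \eqref{eq:HJ} gives $\kappa\leqslant1-\lambda(G)$ for all $\lambda\in\Sigma$.
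\end{proof}

Let now $G$ be a face with $A_G$ non-defective, and let $D_G=\{\Delta_{A_G}=0\}\subset\C^A$. Fix $a\in A_G$. By (D1), near a general point of $D_G$ we can use the coordinates
\begin{equation}\label{eq:coordinates}
f=p+g+sx^a,\qquad p\in\nabla_{A_G},\quad g\in\C^{A\setminus G},\quad s\in\C.
\end{equation}
Each critical value has an expansion $v=s^\nu C(p,g,s^{1/k})$.

\begin{Lemma}\label{lem:leading}
If $\nu>0$, then $\nu\leqslant\theta^-(G)$, and the leading coefficient $C(p,g,0)$ is homogeneous of degree $1-\nu$ in $g$.
\end{Lemma}

\begin{proof}
Fix $(p,g)$, let $s\to0$, and put $y_b=\partial_b\log v$. Then $y_b=O(1)$ for $b\notin G$. View $z=(sy_b)_{b\in A_G}$ as a linear form on $\C^{A_G}$. It is $O(s)$ on the tangent space of $\nabla_{A_G}$ at $p$, and $z_a\to\nu$. Therefore
\[z=z_a\xi+O(s),\]
where $\xi$ is the conormal vector from (D1), normalised by $\xi_a=1$. By \eqref{eq:HJ}, we get $|v|^{-1}=\prod|y_b|^{\lambda_b}=O(|s|^{-\lambda(G)})$ for every $\lambda\in\Sigma$. This proves the inequality.

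All coordinates of $\xi$ are nonzero, so those of $z$ are nonzero for small $s$. By \eqref{eq:gradient}, it follows that $z\in X_{A_G}$. The restriction of the linear function $p$ to this manifold vanishes to order two along $\C^\star\xi$. Hence $p(z)=O(s^2)$. Euler's identity for $v$ reads
\[1=\frac{p(z)}{s}+z_a+\sum_{b\notin G}c_by_b.\]
In the limit, it becomes $\sum_{b\notin G}c_b\,\partial_b\log C(p,g,0)=1-\nu$.
\end{proof}

\subsection{The Hartogs radius}
For $f\in\Omega$, let $\Pi_f$ be the image of $\pi_1(\cU_A,f)$ in $\pi_1(\cU_B,f)$. For $\varrho>0$, consider the punctured disc
\[K_\varrho(f)=\{f+vx^m\in\cU_B\mid|v|<\varrho\}.\]

\begin{Definition}
The \emph{radius} $r(f)\in(0,\infty]$ is the supremum of the $\varrho$ such that $\pi_1(K_\varrho(f),f)$ maps into $\Pi_f$.
\end{Definition}

The part of $\cU_B$ lying over $\Omega$ is Zariski open. It is a fibre bundle over $\Omega$, with fibre $K_\infty(f)$ and with the section $v=0$. So $\pi_1(\cU_B,f)$ is generated by $\Pi_f$ and the loops in $K_\infty(f)$. Proposition \ref{prop:add} therefore holds as soon as $r(f)=\infty$ for one $f\in\Omega$. From now on, \emph{we assume that $r$ is finite on $\Omega$} and look for a contradiction.

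\begin{Lemma}\label{lem:min}
Near each point of $\Omega$, we have $r=\min_{j\in J}|v_j|$ for some nonempty set $J$ of branches of the critical value. In particular, $-\log r$ is continuous and plurisubharmonic on $\Omega$.
\end{Lemma}

\begin{proof}
Let $\varrho=r(f_0)$. Choose a geometric system of simple loops around the critical values with $|v_j(f_0)|\leqslant\varrho$. We take the loops around those with $|v_j(f_0)|<\varrho$ inside a smaller disc, and let the other loops leave that disc radially. This system persists for $f$ near $f_0$. For $\varrho'$ near $\varrho$, the group $\pi_1(K_{\varrho'}(f))$ is generated by the loops with $|v_j(f)|<\varrho'$. Whether a given loop lies in $\Pi_f$ does not depend on $f$. So we can take for $J$ the set of loops that are not in $\Pi_f$. It is nonempty because $r(f_0)=\varrho$.
\end{proof}

Consider the coordinates \eqref{eq:coordinates} near a general point of $D_G$. The function $r$ is continuous on the connected set $s\neq0$, and at each point it is the modulus of a critical value. Hence there is an exponent $\nu_G$ such that $r/|s|^{\nu_G}$ is locally bounded above and away from zero. The exponent is the same at all general points of $D_G$, which form a connected set. For the same reason, the limit
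\begin{equation}\label{eq:R}
R(p,g)=\lim_{s\to0}\ r(p+g+sx^a)/|s|^{\nu_G}
\end{equation}
exists, and it equals $|C(p,g,0)|$ for one of the critical values with exponent $\nu_G$. We call the face $G$ \emph{bad} if $A_G$ is non-defective and $\nu_G>0$.

\begin{Lemma}\label{lem:bad}
A bad face does not contain $m$.
\end{Lemma}

\begin{proof}
Let $A_G$ be non-defective and $m\in G$. Then $m\in\Z A_G$, so $\mult(A,G)=\mult(B,G)$ by (D3). The polynomial $\Delta_{B_G}$ is non-constant and vanishes on $D_G$. By (D4), $E_B$ restricts to $E_A$. Comparing the orders of vanishing along $D_G$, we see that $\Delta_{B_G}$ has order one on $\C^A$ and that no other factor of $E_B$ vanishes on $D_G$.

Near a general point of $D_G$, the complement of $\cU_B$ is therefore a smooth hypersurface transverse to $\C^A$. The local fundamental group of $\cU_B$ is then generated by a loop in $\cU_A$. So $r$ is bounded away from zero near this point.
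\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:add}]
On $\Omega$, consider the plurisubharmonic function
\[\psi=-\log r+\sum_{G\text{ bad}}\nu_G\log|\Delta_{A_G}|.\]
It is bounded above near a general point of each $D_G$. It is also bounded above near each point of $\cU_A$, where the critical values stay away from zero. Plurisubharmonic functions extend across hypersurfaces along which they are bounded above, and across analytic sets of codimension two \cite{GR}. So $\psi$ extends to a plurisubharmonic function on $\C^A$.

Fix a vertex $a$ of $F$. We claim that some bad face contains $a$. If not, then $\psi+\log r$ is constant on a general line $\{f+\tau x^a\mid\tau\in\C\}$. Lemma \ref{lem:growth} for the face $\{a\}$, together with homogeneity, gives $r\geqslant c|\tau|^{\theta^+(\{a\})}$ for large $\tau$. The exponent is positive. So $\psi$ is subharmonic on this line and tends to $-\infty$ at infinity. Then it is identically $-\infty$, which is absurd.

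Let $G$ be a maximal bad face containing $a$, and put $\nu=\nu_G$. Take a general $(p,g)\in D_G$ and set
\[f_{s,\epsilon}=p+sx^a+\epsilon g.\]
Let $G'\neq G$ be another bad face. Write
\[\Delta_{A_{G'}}(f^\epsilon)=\epsilon^j\big(\Delta'(f)+O(\epsilon)\big),\qquad\Delta'\neq0,\]
with $f^\epsilon$ as in Lemma \ref{lem:growth}. By maximality, $G\not\subset G'$. So $\Delta'$ omits one of the variables of $\Delta_{A_G}$, and it does not vanish on $D_G$. Thus $\Delta_{A_{G'}}(f_{s,\epsilon})$ is $\epsilon^j$ times a unit near $(s,\epsilon)=(0,0)$. Also, $\Delta_{A_G}(f_{s,\epsilon})$ is $s$ times a unit. We conclude that there is $\eta>0$ such that, for all small $\epsilon>0$, the function
\[s\longmapsto\nu\log|s|-\log r(f_{s,\epsilon})\]
is subharmonic on the disc $|s|<\eta$.

Since $(p,g)$ is general, $f_{s,1}\in\Omega_G$ for all but finitely many $s$. Choose a circle $|s|=\eta'<\eta$ that avoids the exceptions. On this circle, Lemma \ref{lem:growth} gives $r(f_{s,\epsilon})\geqslant c\,\epsilon^{1-\theta^+(G)}$. By the maximum principle and \eqref{eq:R},
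\[R(p,\epsilon g)\geqslant c'\epsilon^{1-\theta^+(G)}\]
for small $\epsilon$, where $c'>0$ does not depend on $\epsilon$. On the other hand, Lemma \ref{lem:leading} gives $R(p,\epsilon g)=O(\epsilon^{1-\nu})$ and $\nu\leqslant\theta^-(G)$. Therefore
\[\theta^+(G)\leqslant\nu\leqslant\theta^-(G).\]
The face $G$ meets $F$ in $a$, and it does not contain $m$ by Lemma \ref{lem:bad}. This contradicts Lemma \ref{lem:integrality}.
\end{proof}

\section{Proofs of Theorem \ref{thm:arithmetic} and Corollary \ref{cor:hyp}}\label{sec:proofs}

Let $(H,S)$ be as in Section \ref{sec:thimbles}, with $d\geqslant2$ even. Let $e_1,\dots,e_5$ be the standard basis of $\Q^5$, and write $he_i$ for $h\otimes e_i$. We equip $\cE=H\otimes\Q^5$ with the symmetric form
\begin{equation}\label{eq:gram}
\begin{aligned}
\langle he_i,h'e_i\rangle&=S(h,h')+S(h',h),\\
\langle he_i,h'e_{i+1}\rangle&=-S(h,h'),\\
\langle he_i,h'e_j\rangle&=0\quad\text{for }|i-j|\geqslant2.
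\end{aligned}
\end{equation}

\begin{Proposition}\label{prop:burau}
Let $V$ and $\Gamma$ be as in Section \ref{sec:criterion}, with $\varepsilon=1$. Assume that there is a linear map $\cE\to V$, not necessarily injective, that preserves the forms and sends every $\delta_\alpha e_i$ to a root. Then condition (b) of Proposition \ref{prop:criterion} holds.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:arithmetic}]
Put $d=n-1$. By convexity, we can choose coordinates $x=(y,z)\in(\C^\star)^d\times\C^\star$ such that the exponents of $1,z,\dots,z^6$ lie in the interior of $P$. Let $B$ be the union of $A$ with these seven points. By Theorem \ref{thm:zariski}, we have $\Gamma_A=\Gamma_B$.

For odd $n$, we choose the sign of the intersection form so that vanishing cycles have square $2$. By the Picard--Lefschetz formula, the nonzero classes of vanishing cycles are roots for $\Gamma_B$. By Lemmas \ref{lem:jordan} and \ref{lem:span}, $V$ is spanned by a connected set of roots. It remains to check condition (a) or (b) of Proposition \ref{prop:criterion}.

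Take a general $g\in\C^B$ and put $W(y)=g(y,1)$. The support of $W$ is the projection of $B$ to $\Z^d$. It is reduced and contains $0$ as an interior point, so Section \ref{sec:thimbles} applies to $W$. Let $Q(w)$ be a general polynomial of degree six, and consider the function $\Phi=W(y)-Q(w)$ on $(\C^\star)^d\times\C$.

By Gabrielov's theorem on sums of functions \cite{Ga}, \cite[Chapter 2]{AGV}, $\Phi$ has a distinguished system of thimbles whose Seifert matrix is the tensor product of those of $W$ and of $Q$. The theorem is usually stated for germs, but its proof applies to any two Lefschetz fibrations: the thimbles of the sum are products of thimbles, and the Seifert form, being an intersection number of thimbles, is multiplicative. For $Q$, we use the standard basis of type $A_5$. Its Seifert matrix has $1$ on the diagonal, $-1$ just above it, and $0$ elsewhere. For odd $n$, the intersection numbers of the vanishing cycles $\delta_\alpha e_i$ of $\Phi$ are thus given by \eqref{eq:gram}. For even $n$, we only retain that $\delta_1e_1$ and $\delta_1e_2$ have intersection number $\pm1$.

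Now consider
\[f_\eta(y,z)=g(y,z)-Q\big((z-1)/\eta\big)\in\C^B.\]
Its truncations to the proper faces of $P$ are those of $g$. In the coordinates $(y,w)$ with $z=1+\eta w$, it converges to $\Phi$ on compact sets as $\eta\to0$. Let $f\in\C^B$ be a general polynomial close to $f_\eta$, with $\eta$ small. The thimbles of $\Phi$ are compact, so they deform to thimbles of $f$. Here we move their paths slightly to avoid the other critical values of $f$. Their boundaries are vanishing cycles in a single fibre $Z_{f-\tau}$, with $f-\tau\in\cU_B$, and their intersection numbers are unchanged.

For even $n$, this gives condition (a). For odd $n$, it gives a map $\cE\to V$ as in Proposition \ref{prop:burau}, and hence condition (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Let $a_1,\dots,a_l$ be the images of the standard basis in $\Z^l/\Z\gamma\simeq\Z^{l-1}$. They lie at height one for the sum of the coordinates. They form a reduced support $A\subset\Z^n$, $n=l-2$, which determines $\gamma$ up to order and sign. A point $\sum\lambda_ia_i$ with $\lambda_i>0$ and $\sum\lambda_i=1$ is a lattice point if and only if $\lambda_i=\{\gamma_i\tau\}$ for some $\tau$. So \eqref{eq:level} says that $P$ has an interior lattice point. By the proof of Corollary \ref{cor:finite}, Theorem \ref{thm:arithmetic} applies to all but finitely many such $\gamma$. Let $\gamma$ be one to which it applies.

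The substitution $z_i=c_ix^{a_i}$ identifies $Z_f$ with the subvariety
\[\textstyle\sum z_i=0,\qquad\prod z_i^{\gamma_i}=\prod c_i^{\gamma_i}\]
of the torus in $\mathbb P^{l-1}$. The map $c\mapsto\prod c_i^{\gamma_i}$ has connected fibres. So $\Gamma_A$ is the monodromy group on $V$ of a one-parameter family, whose base is $\mathbb P^1\setminus\{0,1,\infty\}$ after rescaling. As $\Gamma_A$ is not cyclic, the local monodromy at $1$ is nontrivial. Under this hypothesis, \cite[Theorem 1.1]{AG} identifies $\gr^W_{n-1}H^{n-1}_c(Z_f,\C)$ with the irreducible hypergeometric local system whose monodromy group is $\Gamma(\gamma)$. By Poincar\'e duality, $V\otimes\C$ is a nonzero quotient of this local system, so the two are isomorphic. Rational representations that are isomorphic over $\C$ are isomorphic over $\Q$. Hence $\Gamma(\gamma)$ is arithmetic.

If $\gamma$ has one negative entry, then \eqref{eq:level} holds for small $\tau>0$. Finally, let $l\leqslant5$, and consider the step function $\sum\{\gamma_i\tau\}$ away from its jumps. It takes values in $\{1,\dots,l-1\}$, and $\tau\mapsto-\tau$ exchanges the values $j$ and $l-j$. If $l=3$ or if \eqref{eq:level} fails, the function therefore takes at most two consecutive values. Its jump at $\tau$ is the order of $q_\infty/q_0$ at $e^{2\pi i\tau}$. So the zeros of $q_0$ and $q_\infty$ interlace on the unit circle, and $\Gamma(\gamma)$ is finite by \cite{BH}.
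\end{proof}

We now turn to Proposition \ref{prop:burau}. The reflections in the vectors $\delta_\alpha e_i$ act on $\cE$, compatibly with the map to $V$. Let $t$ be as in \eqref{eq:t}, and let $H_1\subset H$ be its generalised eigenspace for the eigenvalue $1$. Any $5\times5$ matrix over $\Q[t^{\pm1}]$ acts on $\cE$. Define such matrices $\pi_i$ by
\[\pi_ie_{i-1}=-te_i,\qquad\pi_ie_i=(1+t)e_i,\qquad\pi_ie_{i+1}=-e_i,\]
and $\pi_ie_j=0$ for $|i-j|\geqslant2$. Then \eqref{eq:gram} says that
\begin{equation}\label{eq:pi}
\langle he_i,y\rangle=S(h,h'),\quad\text{where }\pi_iy=h'e_i.
\end{equation}

Put $\sigma_i=s_{\delta_1e_i}\cdots s_{\delta_Ne_i}$. Applying the reflections one after the other and using that $S$ is triangular, we find that $\sigma_iy=y-h'e_i$, where $S(\delta_\alpha,h')=\langle\delta_\alpha e_i,y\rangle$ for all $\alpha$. So $\sigma_i=1-\pi_i$. These are the matrices of the reduced Burau representation.

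\begin{Lemma}\label{lem:commutator}
There are a word $M$ in $\sigma_1,\sigma_2,\sigma_3$ and an index $\alpha$ with the following properties. We have $(M-1)^2=0$ on $\cE$, and the vector $u=(M-1)\delta_\alpha e_4$ is not orthogonal to $He_1+He_2+He_3$.
\end{Lemma}

\begin{proof}
Over the field of rational functions in $t$, let $p$ be the projection onto $\langle e_3\rangle$ along $\ker\pi_3$. Let $q$ be the projection onto $\langle e_1,e_2\rangle$ along $\ker\pi_1\cap\ker\pi_2$. The denominators of $p$ and $q$ are $1+t$ and $1+t+t^2$ respectively. The matrix $\sigma_3$ acts on $e_3$ by $-t$, and $(\sigma_1\sigma_2)^3$ acts on $\langle e_1,e_2\rangle$ by $t^3$. Choose $k$ such that $t^k$ is unipotent on $H$, and put
\[X=\sigma_3^{2k}=1+(t^{2k}-1)p,\qquad Y=(\sigma_1\sigma_2)^{3k}=1+(t^{3k}-1)q.\]
The two denominators are coprime. So for every eigenvalue $\zeta$ of $t$, at least one of $X$ and $Y$ is congruent to $1$ modulo $t-\zeta$. For $\zeta=1$, both are.

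Define the group commutators $M_1=[X,Y]$ and $M_{j+1}=[Y,[X,M_j]]$, and put $M=M_{d/2}$. If two invertible matrices are congruent to $1$ modulo $(t-\zeta)^i$ and $(t-\zeta)^j$, with $i,j\geqslant0$, then their commutator is congruent to $1$ modulo $(t-\zeta)^{i+j}$. Hence $M-1$ is divisible by $(t-\zeta)^{d/2}$ for every eigenvalue $\zeta$, and also by $(t-1)^d$. By Lemma \ref{lem:jordan}, it follows that $(M-1)^2=0$ on $\cE$.

At $t=1$, the matrices $p$ and $q$ become orthogonal projections $p_0$ and $q_0$ in the Euclidean root space $A_5$. We have $q_0e_3=-\frac13(e_1+2e_2)$, so $p_0q_0p_0=\frac13p_0$. For Lie brackets, this gives
\[\big[q_0,[p_0,[p_0,q_0]]\big]=-\tfrac13[p_0,q_0].\]
The leading term of a group commutator is the Lie bracket of the leading terms. Therefore
\[M\equiv1+c\,(t-1)^d[p_0,q_0]\mod(t-1)^{d+1},\qquad c\neq0.\]
Moreover, $[p_0,q_0]e_4=\frac12q_0e_3\neq0$.

By Lemma \ref{lem:jordan}, there is $\alpha$ such that $(t-1)^d$ does not kill the $H_1$-component of $\delta_\alpha$. Then $u=(M-1)\delta_\alpha e_4$ lies in $He_1+He_2+He_3$ and has a nonzero component in $H_1\otimes\Q^5$. The matrix of $\pi_1+\pi_2+\pi_3$ on $\langle e_1,e_2,e_3\rangle$ has determinant $1+t+t^2+t^3$, which is invertible on $H_1$. So $\pi_iu\neq0$ for some $i\leqslant3$. We conclude by \eqref{eq:pi}, since $S$ is nondegenerate.
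\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:burau}]
We denote vectors of $\cE$ and their images in $V$ by the same letters. Let $M$, $\alpha$ and $u$ be as in Lemma \ref{lem:commutator}, and put $\rho=\delta_\alpha e_4$. Choose a root $\rho'=\delta_\beta e_i$, $i\leqslant3$, with $\langle u,\rho'\rangle\neq0$. In particular, $u\neq0$ in $V$.

Since $M$ is an isometry and $(M-1)^2=0$, the vector $u$ is isotropic. The vector $M\rho=\rho+u$ is a root, so $\langle\rho,u\rangle=0$. A direct computation gives
\[s_{\rho+u}\,s_\rho=\exp(-u*\rho).\]
Hence $\rho\in L(u)$.

All the roots $\delta_je_5$ are orthogonal to $u$. They form a connected set by Lemma \ref{lem:jordan}, and $\langle\rho,\delta_\alpha e_5\rangle=-1$. Applying (U2) repeatedly, we obtain $He_5\subset L(u)$. The reflection $s_{\rho'}$ fixes $He_5$ pointwise. So $\tilde u=s_{\rho'}u$ is orthogonal to $He_5$ and satisfies $He_5\subset L(\tilde u)$. Moreover,
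\[\langle u,\tilde u\rangle=-\langle u,\rho'\rangle^2\neq0.\]

By \eqref{eq:t}, the operator $t$ is an isometry of $S$, so $S$ is nondegenerate on $H_1$. The form on $H_1e_5$ is $S(h,(1+t)h')$. It is therefore nondegenerate, and $H_1e_5$ embeds in $V$. This space has dimension at least $d+1\geqslant3$. It contains a nonzero vector of the form $(t-1)^dhe_5$, which is isotropic because $(t-1)^{2d}=0$ on $H_1$. Thus
\[V_0=\Q u\oplus\Q\tilde u\oplus H_1e_5\]
is nondegenerate, of dimension at least $5$ and Witt index at least $2$. We have shown that $L(u)\supset u^\perp\cap V_0$ and $L(\tilde u)\supset\tilde u^\perp\cap V_0$. By (U3), $\Gamma$ contains a finite index subgroup of $\Aut(V_0\cap V_\Z)$ acting trivially on $V_0^\perp$. This implies condition (b).
\end{proof}

\end{document}
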